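# The Query Complexity of Coarse Correlated Equilibria

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to logarithmic factors, how many expected-payoff queries a deterministic algorithm needs to find an ε-coarse correlated equilibrium of an $N$-player game with many actions. The answer is $\min\{\varepsilon^{-2},(N/\varepsilon)^{2/3}\}$. The previous upper bound was $\min\{\varepsilon^{-2},\sqrt N/\varepsilon\}$, and the previous lower bound was $\varepsilon^{-2/3}$. The algorithm learns a three-way tensor by least-change secant updates. The lower bound also shows that regret $\sqrt N$ is optimal, up to logarithms, for deterministic learning in self-play.

## 1. Problem and results

A game has $N\ge2$ players, $m\ge2$ actions per player, and payoffs $u_i:[m]^N\to[0,1]$. A distribution $\sigma$ on $[m]^N$ is an *ε-coarse correlated equilibrium* (ε-CCE) if

$$\mathbb E_{a\sim\sigma}[u_i(b,a_{-i})-u_i(a)]\le\varepsilon\qquad\text{for all } i,b.$$

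A *query* is a profile $x$ of mixed strategies. It returns all $Nm$ expected payoffs $u_i(b,x_{-i})$. This is the feedback in one round of full-information learning. For two players it is a pair of matrix–vector products. Let $\mathsf Q(N,m,\varepsilon)$ be the least number of queries with which a deterministic algorithm finds an ε-CCE of every game.

### Previous results

**General games.** Hedge gives $\mathsf Q=O(\varepsilon^{-2}\log m)$ [1]. Daskalakis, Fishelson and Golowich [2] obtained $\tilde O(N/\varepsilon)$. Horizon-independent regret was achieved in 2026 [3, 4, 5]. Soleymani and Piliouras [5] prove regret $O(\sqrt N\log m)$, which gives $\mathsf Q=O(\sqrt N\log m/\varepsilon)$. To my knowledge, no exponent below 1 in $1/\varepsilon$ was known with polylogarithmic dependence on $m$, even for two players.

**Two-player zero-sum games.** Karmarkar, O'Carroll and Sidford [6] solve this special case with $\tilde O(\varepsilon^{-2/3})$ queries. Their proximal method uses monotonicity, which general games lack.

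**Lower bounds.** Kornowski and Shamir [7] prove $\tilde\Omega(\varepsilon^{-2/3})$ for zero-sum games, and Wu and Fang [8] extend this to randomized algorithms. These bounds apply to CCEs, whose marginals solve a zero-sum game. Tsuchiya [9] proves an $\Omega(\log m)$ regret lower bound for all deterministic two-player dynamics. None of these bounds grows with $N$.

### New results

**Theorem 1.** For $0<\varepsilon\le1/2$,

$$\mathsf Q(N,m,\varepsilon)=O\!\left(\Big(\frac N\varepsilon\Big)^{2/3}\log m\,\log^{5/3}\frac{N\log m}{\varepsilon}\right).$$

The algorithm uses $\mathrm{poly}(N,m,1/\varepsilon)$ elementary operations, linear programs and symmetric eigenvalue computations, all of polynomial size.

**Theorem 2.** There are absolute constants $c,C,\varepsilon_0>0$ such that, for $N\ge2$, $\varepsilon\le\varepsilon_0$ and $m\ge\varepsilon^{-C}$,

$$\mathsf Q(N,m,\varepsilon)\ge c\,\frac{\min\{\varepsilon^{-2},(N/\varepsilon)^{2/3}\}}{\log^3(1/\varepsilon)}.$$

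This holds even if a query may be any correlated distribution $\sigma$, answered by all $u_i(b,\sigma_{-i})$.

Together with Hedge, these theorems determine $\mathsf Q$ up to factors polylogarithmic in $m/\varepsilon$ whenever $m\ge\varepsilon^{-C}$. Some lower bound on $m$ is necessary, because the ellipsoid method needs only $\mathrm{poly}(N,m)\log(1/\varepsilon)$ queries [10].

**Corollary 3.** For large $N$, every deterministic learning dynamics has a game with $N$ players and $\mathrm{poly}(N)$ actions in which some player's regret reaches $\Omega(\sqrt N/\log^3N)$. This holds even if the players share all their observations.

*Proof.* Take $\varepsilon=N^{-1/2}$ and $T=\Theta(N/\log^3N)$ below the bound of Theorem 2. In some game, the average of the first $T$ distributions of play is not an ε-CCE. Some player's regret therefore exceeds $\varepsilon T$. ∎

So the regret bound of [5] is optimal up to logarithms. Our algorithm is centralized and is not itself a no-regret dynamics. The optimal dependence on $N$ for randomized algorithms remains open.

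### Method and credit

Welzel and Hauser [11] observe that, for tensors of any order, a least-change secant update acts on the error as an orthogonal projection in a weighted Frobenius norm. The squared secant residuals therefore telescope. Their telescoping argument requires the drift of the derivative and of the weights to be summable.

Our weighted Jacobians drift too much for that, since we control only sums of *squared* drifts. We therefore raise the order of the tensor. Adding a time mode encodes all the Jacobians in one fixed three-way tensor of small norm, to which the projection argument applies.

Frobenius potentials in local norms and dyadic decompositions are also used in [6]. Square-root coordinates are used in [5], logarithmic regularization of lifted strategies in [12], and nested Bregman projections in [13]. The lower bound concatenates chains like those of [7], in the spirit of [14].

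Sections 2 and 3 use independent notation.

## 2. The upper bound

### 2.1 Square-root coordinates

Let $K=Nm$, and index $\mathbb R^K$ by pairs $k=(i,b)$. Write $z_i\in\mathbb R^m$ for player $i$'s block and $|\cdot|$ for the Euclidean norm. Squares, square roots and the product $\circ$ of vectors are coordinatewise.

For $z\in\mathbb R^K$, let $x_i=z_i^2/|z_i|^2$, with $x_i$ uniform if $z_i=0$. Define

$$F_{(i,b)}(z)=u_i(b,x_{-i})-u_i(x)\in[-1,1].$$

One query computes $F(z)$. The identity underlying [10] reads

$$\langle z^2,F(z)\rangle=0.\tag{1}$$

We seek a convex combination of values of $F$ whose coordinates are all at most ε.

For a unit vector $z$ with positive entries, let $W_z$ be the diagonal matrix equal to $(1+1/(N|z_i|^2))^{-1/2}$ on block $i$. Put

$$\|s\|_z^2=|W_z^{-1}s|^2=|s|^2+\frac1N\sum_i\frac{|s_i|^2}{|z_i|^2},\qquad J(z)=\operatorname{diag}(z)\,DF(z)\,W_z.$$

**Lemma 4.** Let $z,\tilde z$ be positive unit vectors and let $h\in\mathbb R^K$.

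(a) Row $k$ of $J(z)$ has norm at most $2\sqrt N z_k$.

(b) The vector $\Delta=F(z+W_zh)-F(z)$ satisfies $\|\Delta\|_\infty\le4\sqrt N|h|$ and $|z\circ\Delta-J(z)h|\le18N|h|^2$.

(c) $\|J(\tilde z)-J(z)\|_F\le40N\|\tilde z-z\|_z$.

*Proof.* At any point with nonzero blocks, put $v_j=z_j/|z_j|$ and $\xi=v_1\otimes\dots\otimes v_N$. Then $F_k=\langle\xi,U_k\xi\rangle$ for a diagonal matrix $U_k$ with entries in $[-1,1]$.

Differentiate in a direction $s$. With $P_j=I-v_jv_j^\top$,

$$v_j'=\frac{P_js_j}{|z_j|},\qquad v_j''=-\frac{2\langle v_j,s_j\rangle P_js_j+|P_js_j|^2v_j}{|z_j|^2}.$$

In particular $|v_j''|\le2|s_j|^2/|z_j|^2$. Let $\varrho^2=\sum_j|s_j|^2/|z_j|^2$. Since $v_j'\perp v_j$, the product-rule terms in $\xi'$ are mutually orthogonal, and so are the mixed terms in $\xi''$. Hence $|\xi'|\le\varrho$ and $|\xi''|\le(2+\sqrt2)\varrho^2$. It follows that

$$|DF_k[s]|\le2\varrho,\qquad |D^2F_k[s,s]|\le9\varrho^2.\tag{2}$$

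For $s=W_zh$ we have $\varrho\le\sqrt N|h|$, which proves (a).

If $\varrho\le1/2$, block norms shrink by at most a factor 2 on the segment from $z$ to $z+s$. Then (2) gives $|\Delta_k|\le4\varrho$ and $|\Delta_k-DF_k[s]|\le18\varrho^2$. If $\varrho>1/2$, the same two bounds follow from $|\Delta_k|\le2$ and (2). This proves (b).

The function $F_k$ is invariant under scaling of blocks. So row $k$ of $J(z)$ equals $\sqrt N z_k\,S_z\nabla F_k(v)$, where $v=(v_j)_j$ and $S_z$ multiplies block $j$ by $(1+N|z_j|^2)^{-1/2}$. We have

$$\|S_z\|\le1,\quad \|S_z-S_{\tilde z}\|\le\tfrac12\sqrt N|z-\tilde z|,\quad |\nabla F_k(v)|\le2,\quad |v-\tilde v|\le2\sqrt N\|\tilde z-z\|_z.$$

By positivity, blocks have squared norm at least $1/2$ on the segment from $v$ to $\tilde v$. Thus (2) gives $|\nabla F_k(v)-\nabla F_k(\tilde v)|\le18|v-\tilde v|$. Changing the three factors one at a time proves (c), with constant $\sqrt N(2+\sqrt N+36\sqrt N)\le40N$. ∎

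### 2.2 A regularizer

Let $\Lambda=\max\{2,\ln m\}$ and $\beta=1-1/\Lambda$. On

$$Y_0=\Big\{y\in\mathbb R^K:\ \sum_ky_k=1,\ \ y_k\ge\frac{\varepsilon}{4K}\Big\}$$

define

$$\psi(y)=\sum_ky_k\ln y_k-\frac{e\Lambda}N\sum_i\ln\sum_by_{ib}^\beta.$$

Each inner sum lies in $[\varepsilon/(4N),e]$. So $\psi$ varies on $Y_0$ by at most

$$R=\ln K+e\Lambda\ln(4eN/\varepsilon).$$

**Lemma 5.** For $y,\tilde y\in Y_0$,

$$\psi(\tilde y)-\psi(y)-\langle\nabla\psi(y),\tilde y-y\rangle\ge\|\sqrt{\tilde y}-\sqrt y\|_{\sqrt y}^2.$$

*Proof.* The entropy contributes $\mathrm{KL}(\tilde y\|y)\ge|\sqrt{\tilde y}-\sqrt y|^2$.

Fix a block $i$. Put $\rho_b=\tilde y_{ib}/y_{ib}$, and let $\pi$ be the distribution proportional to $y_{ib}^\beta$. Since $m^{1-\beta}\le e$, we have $\pi_b\ge y_{ib}/(e\|y_i\|_1)$. The Bregman divergence of $-\ln\sum_by_{ib}^\beta$ is

$$-\ln\mathbb E_\pi\rho^\beta+\beta(\mathbb E_\pi\rho-1)\ \ge\ \mathbb E_\pi[1-\beta+\beta\rho-\rho^\beta]\ \ge\ (1-\beta)\,\mathbb E_\pi(1-\sqrt\rho)^2.$$

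The last step is the AM–GM inequality $(2\beta-1)\rho+2(1-\beta)\sqrt\rho\ge\rho^\beta$. The right side is at least $|\sqrt{\tilde y_i}-\sqrt{y_i}|^2/(e\Lambda\|y_i\|_1)$. Sum over $i$. ∎

### 2.3 Solving the local model with two points

The next lemma takes the place of monotonicity. Fix a positive unit vector $z$, and write $W=W_z$ and $\mathbb B=\{h:|h|\le\delta\}$. For a matrix $B$, define

$$f(h)=\langle(z+Wh)^2,F(z)\rangle,\qquad G(h',h)=f(h')-f(h)+2\langle W(h'-h),Bh\rangle.$$

**Lemma 6.** Suppose each row $k$ of $B$ has norm at most $2\sqrt Nz_k$. One can compute a distribution $\pi$ on at most two points of $\mathbb B$ such that

$$\mathbb E_{h\sim\pi}G(h',h)\le3\sqrt N\delta^3\qquad\text{for all }h'\in\mathbb B.$$

*Proof.* For a quadratic polynomial $q$, let $\nu$ be the top eigenvalue of its quadratic part, and set

$$\bar q(h)=q(h)+\max\{\nu,0\}(\delta^2-|h|^2).$$

Then $\bar q$ is concave and $\bar q\ge q$ on $\mathbb B$.

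Every $h\in\mathbb B$ is the mean of a distribution on at most two points of $\mathbb B$ with $\mathbb Eq=\bar q(h)$. If $\nu\le0$, use a point mass. Otherwise use the endpoints of the chord through $h$ along a top eigenvector. The function $\bar q$ is affine on this chord and equals $q$ at its ends.

Let $g(h)=f(h)+2\langle Wh,Bh\rangle$, and consider the concave–convex function

$$\bar G(h',h)=\bar f(h')+2\langle Wh',Bh\rangle-\bar g(h).$$

Fix $h'\in\mathbb B$. Take a random $H\in\mathbb B$ with mean $h'$ and $\mathbb Ef(H)=\bar f(h')$. Set

$$S=WH,\qquad s=\sqrt{\mathbb E(z+S)^2}-z,\qquad h=W^{-1}s.$$

The triangle inequality in $L^2$ gives $s_k^2\le\mathbb ES_k^2$, so $h\in\mathbb B$. By construction, $f(h)=\bar f(h')$ and $2z_k(\mathbb ES_k-s_k)=s_k^2-\mathbb ES_k^2$. Therefore

$$\bar G(h',h)\le2\langle\mathbb ES-s,Bh\rangle=\sum_k(s_k^2-\mathbb ES_k^2)\frac{(Bh)_k}{z_k}\le2\sqrt N\delta^3.$$

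By the minimax theorem, $\min_h\max_{h'}\bar G\le2\sqrt N\delta^3$. Solve this saddle problem to accuracy $\sqrt N\delta^3$, obtaining $\bar h$. Let $\pi$ be the two-point distribution with mean $\bar h$ and $\mathbb E_\pi g=\bar g(\bar h)$. Then $\mathbb E_\pi G(h',h)\le\bar G(h',\bar h)$ for every $h'\in\mathbb B$. ∎

### 2.4 The secant update

For $\mathcal C\in\mathbb R^{K\times K\times T}$, let $\mathcal C[\tau]$ be the matrix obtained by contracting the third mode with $\tau$. For nonzero $h$ and $\tau$, the tensor nearest to $\mathcal C$ in Frobenius norm that satisfies the secant equation $\mathcal C^+[\tau]h=d$ is

$$\mathcal C^+=\mathcal C+\frac{(d-\mathcal C[\tau]h)\otimes h\otimes\tau}{|h|^2|\tau|^2}.\tag{3}$$

This is the update of [11] without the symmetry constraint. It changes each slice $\mathcal C_{k,\cdot,\cdot}$ only along $h\otimes\tau$. So for every tensor $\mathcal C^*$, Pythagoras' theorem gives

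$$\|\mathcal C^+-\mathcal C^*\|_F^2=\|\mathcal C-\mathcal C^*\|_F^2-\frac{|(\mathcal C-\mathcal C^*)[\tau]h|^2-|d-\mathcal C^*[\tau]h|^2}{|h|^2|\tau|^2}.\tag{4}$$

### 2.5 The algorithm

Set

$$\lambda=\ln\frac{N\Lambda}\varepsilon,\qquad\delta^3=\frac{\varepsilon}{1200N\lambda},\qquad\theta=\frac\varepsilon{16\delta}.$$

Let $T=2^L$ be the least power of two exceeding $2R/\delta^2$. Then $R=O(\Lambda\lambda)$ and $L=O(\lambda)$.

For $0<t<T$, let $t^-$ be $t$ with its lowest nonzero binary digit cleared. For $0\le t<T$, let $\tau_t$ be the indicator vector of $\{t,t^-,(t^-)^-,\dots,0\}$. Thus $|\tau_t|^2\le L+1$.

Start with $\mathcal C=0$. For $t=0,1,\dots$, as long as $Y_t\ne\emptyset$, do the following.

1. Find $y_t\in Y_t$ with $\langle\nabla\psi(y_t),y-y_t\rangle\ge-\delta^2/2$ for all $y\in Y_t$. Put $z=z^{(t)}=\sqrt{y_t}$ and $W=W_z$. Query $F(z)$.
2. Project $\mathcal C$, in Frobenius norm, onto the convex set where each row $k$ of $\mathcal C[\tau_t]$ has norm at most $2\sqrt Nz_k$. Put $B=\mathcal C[\tau_t]$.
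3. Obtain $\pi$ from Lemma 6. For each $h$ in its support, query $F(z+Wh)$ and put $d_h=z\circ(F(z+Wh)-F(z))$.
4. If $|d_h-Bh|>\theta$ for one such $h$, apply (3) with $(d_h,h,\tau_t)$ and return to step 2.
5. Otherwise put $r_t=\mathbb E_\pi F(z+Wh)$ and $Y_{t+1}=\{y\in Y_t:\langle y,r_t\rangle\ge\varepsilon/2\}$.

### 2.6 Proof of Theorem 1

**Each cut removes a ball.** Suppose step 5 is reached, and let $y\in Y_0$ satisfy $\|\sqrt y-z\|_z\le\delta$. Write $\sqrt y=z+s'$, where $s'=Wh'$ and $h'\in\mathbb B$. For $h$ in the support of $\pi$, put $s=Wh$ and $\Delta=F(z+s)-F(z)$. By (1) and Lemma 4(b),

$$\begin{aligned}\langle y,F(z+s)\rangle&=\langle(z+s')^2-(z+s)^2,\,F(z)+\Delta\rangle\\&=G(h',h)+2\langle s'-s,d_h-Bh\rangle+\langle s'^2-s^2,\Delta\rangle\\&\le G(h',h)+4\delta\theta+8\sqrt N\delta^3.\end{aligned}$$

Averaging gives $\langle y,r_t\rangle\le\varepsilon/4+11\sqrt N\delta^3<\varepsilon/2$. Hence $y\notin Y_{t+1}$.

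**The number of cuts.** For $t'>t$ we have $y_{t'}\in Y_{t+1}$. The preceding paragraph, Lemma 5 and step 1 give

$$\delta^2<\|z^{(t')}-z^{(t)}\|_{z^{(t)}}^2\le\psi(y_{t'})-\psi(y_t)+\delta^2/2.$$

Consequently

$$\delta^2<\|z^{(t')}-z^{(t)}\|_{z^{(t)}}^2\le2\big(\psi(y_{t'})-\psi(y_t)\big).\tag{5}$$

So $\psi(y_t)$ increases by more than $\delta^2/2$ with each index. Every index at which step 1 runs satisfies $t\le2R/\delta^2<T$.

**The number of secant updates.** For these finitely many indices, write $J_t=J(z^{(t)})$. Define $\mathcal C^*$ to have time slice $J_0$ at time 0, slice $J_t-J_{t^-}$ at each other index reached, and zero elsewhere. Then

$$\mathcal C^*[\tau_t]=J_t.$$

Indices with the same lowest nonzero digit give intervals $[t^-,t]$ with disjoint interiors. Apply Lemma 4(c) and sum (5) over each of these $L$ families. With Lemma 4(a) for $J_0$, this gives

$$\|\mathcal C^*\|_F^2\le4N+3200N^2RL.$$

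By Lemma 4(a), step 2 never increases the distance to $\mathcal C^*$. In step 4, Lemma 4(b) gives

$$|d_h-\mathcal C^*[\tau_t]h|\le18N\delta^2\le\theta/4,$$

so an update occurs only when $|(\mathcal C-\mathcal C^*)[\tau_t]h|\ge3\theta/4$. By (4), each update reduces the squared distance by at least $\theta^2/(2(L+1)\delta^2)$. The number of updates is therefore

$$O\!\left(\frac{N^2RL^2\delta^4}{\varepsilon^2}\right)=O\!\left(\frac R{\delta^2}\right).$$

The algorithm thus stops after $O(R/\delta^2)=O((N/\varepsilon)^{2/3}\Lambda\lambda^{5/3})$ queries.

**The output.** When $Y_t$ is empty, linear programming duality gives a convex combination $\bar r$ of $r_0,\dots,r_{t-1}$ with $\langle y,\bar r\rangle<\varepsilon/2$ on $Y_0$. Testing $y=(1-\varepsilon/4)e_k+\frac{\varepsilon}{4K}\mathbf 1$ gives $\bar r_k<\varepsilon$ for every $k$. The corresponding mixture of queried product distributions is an ε-CCE.

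**Computation.** The Hessian of $\psi$ is polynomially bounded on $Y_0$. So the Frank–Wolfe method implements step 1 with polynomially many linear programs [15]. Step 2 rescales the overlong rows of $\mathcal C[\tau_t]$ and adds the change, tensored with $\tau_t/|\tau_t|^2$, to $\mathcal C$. Lemma 6 needs two top eigenpairs and polynomially many projected subgradient steps on Euclidean balls. ∎

## 3. The lower bound

### 3.1 From bit games to exact oracle lower bounds

Let $\Omega=\{\pm1\}^d$, and call its coordinates *levels*. Let $q$ be uniform on $\Omega$, and let $p$ be the product distribution with mean $\mu$. Then

$$\mathbb E_q(p/q)^2=\prod_l(1+\mu_l^2)\le e^{|\mu|^2}.\tag{6}$$

A *bit game* with $n$ players has payoffs $\Phi_i:\Omega^n\to\mathbb R$. Its *gain* is

$$\Gamma(\omega)=\frac1n\sum_i\big(\mathbb E_{\alpha\sim p}\Phi_i(\alpha,\omega_{-i})-\Phi_i(\omega)\big).$$

Call the game an *η-chain* if the following holds for all $i$ and $0\le t<d$. Averaging $\Phi_i$ over the *other* players' bits at levels above $t$ gives a function that is uniformly within η of one that does not depend on player $i$'s bits above level $t+1$.

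**Lemma 7.** Let $0<g\le1$, $\eta=g/(64d)$ and $|\mu|^2\le2$. Suppose an $N$-player η-chain has $|\Phi_i|\le1$. Suppose also that averaging Γ over the level-$d$ bits always gives at least $g$. Then $\mathsf Q(N,m,g/8)\ge d$ for all $m\ge(Nd/g)^{C'}$, even with correlated queries. Here $C'$ is an absolute constant.

*Proof.* Fix an algorithm making $d-1$ queries $\sigma_1,\dots,\sigma_{d-1}$, and call its output $\sigma_d$. We construct a game with payoffs in $[-2,2]$ in which $\sigma_d$ is not a $(g/2)$-CCE. Rescaling to $[0,1]$ proves the lemma.

*Staged games.* Draw independent uniform vectors $\xi_{i,b}\in\Omega$. For each level $t$, some actions will be declared *heavy*, using only the entries of ξ below level $t$.

At stage $t$, action $b$ of player $i$ generates a random element of Ω. Its bit at level $l$ is $\xi_{i,b,l}$ if $l\le t$ and the action is not heavy at level $l$. All its other bits are independent fair coins.

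For $f:\Omega^N\to\mathbb R$, let $f^t(a)$ be the resulting expectation of $f$ at the action profile $a$. The stage-$t$ game is $u_i^t=\Phi_i^t$. Query $t$ is answered from a perturbation $\tilde u^t$ of $u^t$, defined below, which depends only on levels at most $t$.

*Hiding a level.* Let $V_t\subset\ell_1([m]^N)$ be spanned by the $\sigma_s$ with $s\le t$, together with their images under resetting any one player's action to 1. Its dimension is at most $D=(N+1)d$. By Auerbach's lemma, it has a basis $(\nu_h)$ of unit vectors in which every ν has coefficients bounded by $\|\nu\|_1$. Put

$$w(i,b)=\sum_h|\nu_h|(\{a:a_i=b\}),\qquad\tau=\frac{\eta^2}{64ND^4}.$$

Declare $(i,b)$ heavy at level $t$ if $w(i,b)>\tau$. Each player has at most $D/\tau$ such actions.

Let $\mathcal F$ consist of Γ and the $N2^d$ functions $f_{i,\alpha}(\omega)=\Phi_i(\alpha,\omega_{-i})$. Fix $f\in\mathcal F$ and condition on the levels below $t$. Then $\langle\nu_h,f^t\rangle$ has mean $\langle\nu_h,f^{t-1}\rangle$.

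Flipping $\xi_{i,b,t}$ changes this quantity by at most $4w(i,b)$, and not at all if $(i,b)$ is heavy. The squares of these bounds sum to at most $16ND\tau$. By McDiarmid's inequality, a deviation above $\eta/D$ has probability at most $2e^{-8D}$. A union bound shows that, with probability above $1/2$,

$$|\langle\nu,f^t-f^{t-1}\rangle|\le\eta\|\nu\|_1\qquad(1\le t\le d,\ f\in\mathcal F,\ \nu\in V_t).\tag{7}$$

We abandon the construction at the first failure of (7).

*Exact consistency.* Put $\tilde u^1=u^1$. Let $t\ge2$, fix $(i,b)$, and let ν lie in the span of the marginals $\sigma_{s,-i}$ with $s<t$. This span embeds isometrically in $V_{t-1}$.

The function $u_i^t(b,\cdot)$ is the average of $f_{i,\alpha}^t$ over the stage-$t$ law of α generated by $b$. By (7), replacing $f^t_{i,\alpha}$ and $f^{t-1}_{i,\alpha}$ by $f^{t-2}_{i,\alpha}$ costs at most $3\eta\|\nu\|_1$ in total.

By the chain property, $f^{t-2}_{i,\alpha}$ is within η of a function that depends on α only through levels at most $t-1$. These levels have the same law at stages $t-1$ and $t$. Hence

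$$|\langle\nu,(u_i^t-u_i^{t-1})(b,\cdot)\rangle|\le5\eta\|\nu\|_1.$$

By Hahn–Banach, this functional on the span is represented by a function $E^t_i(b,\cdot)$ of $a_{-i}$ with supremum norm at most $5\eta$. Set

$$\tilde u^t=\tilde u^{t-1}+u^t-u^{t-1}-E^t.$$

This preserves all earlier answers exactly. So $\tilde u^d$ reproduces the whole transcript, and it is uniformly within $5d\eta$ of $u^d$.

*A profitable deviation.* By (7), $\langle\sigma_d,\Gamma^d\rangle\ge\langle\sigma_d,\Gamma^{d-1}\rangle-\eta\ge g-\eta$. Thus some player would gain at least $g-\eta$ in $u^d$ by generating its bits from $p$. It remains to simulate $p$ by a mixed action.

Let $\Lambda=\min\{p/q,1/\eta\}$. By (6), $\mathbb E_q|p/q-\Lambda|\le8\eta$. Give action $b$ of player $i$ the weight $\Lambda(\xi_{i,b})/m$. Consider as test functions the constant 1 and all the functions $\Phi_i(\cdot,\omega_{-i})$, of which there are at most $N2^{Nd}$.

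Suppose $m$ exceeds a large constant times $Nd/\eta^4$. By Hoeffding's inequality, with probability above $1/2$, all weighted sums of test functions are within η of their means. Suppose also that $m\ge dD/(\tau\eta^2)$. Then deleting every action that is ever heavy changes these sums by at most η. After normalization, we obtain a mixed action that simulates $p$ within $20\eta$ against every $\omega_{-i}$.

Some choice of ξ satisfies both this event and (7). In the resulting game $\tilde u^d$, a player gains at least $g-21\eta-10d\eta>g/2$. ∎

### 3.2 Amplification with bounded payoffs

We want pairwise interactions of strength $n^{-1/2}$ rather than $n^{-1}$. Their sum is usually bounded, but correlated players can make it large. The next lemma bounds the payoffs without losing gain at any profile.

**Lemma 8.** Let $\ell\ge1$ and $2\le n\le e^\ell$, and assume $\mathbb E_q(p/q)^2-1\le\min\{1,\ell^2/n\}$. Let $M:\Omega^2\to[-1,1]$ be antisymmetric, with $\mathbb E_{\alpha\sim q}M(\alpha,\beta)=0$ for all β. There is an $n$-player bit game Ψ with payoffs $O(\ell)$ and gain

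$$\Gamma(\omega)\ge\frac{n-1}{n^{3/2}}\sum_j\mathbb E_{\alpha\sim p}M(\alpha,\omega_j)-O(n\ell^2e^{-\ell/2}).$$

Its payoffs are invariant under applying to all players any bijection of Ω that preserves $M$.

*Proof.* Put $r=n^{-1/2}$ and $A=C_2\ell$, for a large absolute constant $C_2$. Define

$$X(\alpha)=r\sum_jM(\alpha,\omega_j),\qquad\rho=q+e^{-\ell}\sum_j\delta_{\omega_j},$$

$$Z=e^{-A}\!\int\cosh X\,d\rho,\qquad I(\alpha)=e^{-A}\!\int\sinh X(\beta)\,M(\beta,\alpha)\,d\rho(\beta),$$

$$\Psi_i(\omega)=\frac{X(\omega_i)-A\,I(\omega_i)}{1+Z}.$$

The invariance is immediate. The payoffs are $O(\ell)$ because $|I|\le Z$ and $|X(\omega_i)|\le\ln(2e^{A+\ell}Z)$.

*Current payoffs.* Antisymmetry gives $\sum_iX(\omega_i)=0$. Therefore

$$\frac1n\sum_i\Psi_i(\omega)=-\frac{ArY}{1+Z},\qquad Y=e^{-A}\!\int X\sinh X\,d\rho\ge0.\tag{8}$$

*Deviation payoffs.* Define $X_i,Z_i,I_i$ by omitting player $i$ from both $X$ and ρ. Put $\pi_i=Z_i/(1+Z_i)$.

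If player $i$ plays α, the new function $X$ differs from $X_i$ by at most $r$ everywhere. The new atom contributes $e^{-A-\ell}\cosh X_i(\alpha)$ to $Z$, and nothing to $I(\alpha)$.

The $q$-mean of this contribution is at most $e^{-\ell}Z_i$. By Markov and Cauchy–Schwarz, it exceeds $rZ_i$ with $p$-probability $O(n^{1/4}e^{-\ell/2})$. Outside that event, the new values $Z'$ and $I'$ satisfy

$$Z'\ge Z_i/e,\qquad|Z'-Z_i|\le3rZ_i,\qquad|I'(\alpha)-I_i(\alpha)|\le2rZ_i.$$

Hence

$$\Psi_i(\alpha,\omega_{-i})=\frac{X_i(\alpha)-AI_i(\alpha)}{1+Z_i}+O\big(r\pi_i(|X_i(\alpha)|+A)\big).$$

On the exceptional event the error is $O(\sqrt n+A)$.

Write $\|\cdot\|$ for the $L^2(q)$ norm. Both $X_i$ and $I_i$ have $q$-mean zero, so Cauchy–Schwarz gives

$$|\mathbb E_pX_i|\le\ell r\|X_i\|,\qquad|\mathbb E_pI_i|\le\ell rZ_i,\qquad\mathbb E_p|X_i|\le\sqrt2\,\|X_i\|.$$

Let $u=A+\ln Z\ge0$. Since $\mathbb E_q\cosh X\le e^u$, we have $q(|X|>u+t)\le2e^{-t}$. Thus $\|X_i\|\le\|X\|+1=O(u+1)$. Also $Z_i\le eZ$.

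Combining these estimates with (8) gives, for a constant $c_1$ independent of $C_2$,

$$\Gamma\ge\frac1n\sum_i\mathbb E_pX_i+\frac r{1+Z}\big[AY-c_1\ell Z(u+A)\big]-O(n\ell e^{-\ell/2}).\tag{9}$$

The first term is the one in the statement. It remains to bound the bracket.

If $u<A/2$, then $Z<e^{-A/2}$, and the bracket is at least $-O(\ell^2e^{-\ell/2})$.

Suppose $u\ge A/2\ge6$. The measure ρ has mass at most 2, so the set $\{|X|\le u-2\}$ contributes at most half of $\int\cosh X\,d\rho=e^u$. Since $x\sinh x\ge(|x|-1)\cosh x$, we get $Y\ge(u-3)Z/2\ge uZ/4$. The bracket is then nonnegative, provided $C_2\ge12c_1$. ∎

### 3.3 One block

From now on, $\ell=C_0\ln(1/\varepsilon)$ and the parameters $n,k,d$ are at most $\varepsilon^{-2}$. Call a quantity *negligible* if it is bounded by $(\ell/\varepsilon)^{O(1)}e^{-\Omega(\ell)}$, with constants independent of $C_0$. For large $C_0$ and small ε, every negligible quantity below is less than $\varepsilon^4$.

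Consider $n$ players and $k$ levels, with positive means satisfying $|\mu|\le1$. Suppose $\kappa>0$ and $w_l:=\kappa/(\mu_l\mu_{l+1})\le k^{-1/2}$ for $l<k$. For $a\in\{0,1\}$, define

$$K_a(\alpha,\beta)=\sum_{l<k,\ l\equiv a\ (\mathrm{mod}\ 2)}w_l(\alpha_{l+1}\beta_l-\alpha_l\beta_{l+1}).$$

Let $M_a$ be $K_a/\ell$ clipped to $[-1,1]$. It is antisymmetric and odd in α.

As a linear form in α, $K_a$ has a coefficient vector of norm at most 1. So under $p$ its mean has absolute value at most 1, and by Hoeffding's inequality clipping has a negligible effect. Put

$$s_l(\omega)=\frac1{n\mu_l}\sum_j\omega_{j,l}.$$

Since $w_l(\mu_{l+1}\beta_l-\mu_l\beta_{l+1})=\kappa(\beta_l/\mu_l-\beta_{l+1}/\mu_{l+1})$, telescoping gives

$$\frac1n\sum_j\mathbb E_{\alpha\sim p}(M_0+M_1)(\alpha,\omega_j)=\frac\kappa\ell(s_1-s_k)+\text{negligible}.\tag{10}$$

**Symmetry observation.** *A bit game that is invariant under all bijections preserving $M_a$ is a 0-chain.*

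Indeed, $M_a$ is preserved by the rotation $(\alpha_l,\alpha_{l+1})\mapsto(\alpha_{l+1},-\alpha_l)$ of any pair occurring in $K_a$. It is also preserved by flipping an unpaired level. The rotation acts transitively on $\{\pm1\}^2$. So averaging over the other players' bits above level $t$ removes the dependence on one's own bits in every pair, or unpaired level, lying above $t$. All remaining levels are at most $t+1$.

**Lemma 9.** Let $n\ge4\ell$, and suppose $\gamma:=(n-1)(nk)^{-3/2}\ge\varepsilon$. Set $\mu_k=\sqrt{\ell/n}$ and $\mu_l=\mu_k/\sqrt k$ for $l<k$. There is a bit game with payoffs $O(\ell)$ that is an η-chain for a negligible η, and whose gain satisfies

$$\Gamma\ge-\gamma/16\ \text{ always},\qquad\Gamma\ge7\gamma/16\ \text{ if }s_k\le1/2.$$

*Proof.* Take $\kappa=\ell/(nk^{3/2})$, so that $w_l\le k^{-1/2}$. We have $|\mu|^2\le2\ell/n$, so (6) gives $\mathbb E_q(p/q)^2-1\le4\ell/n$. Lemma 8 therefore applies to $M_0$ and $M_1$, giving games $\Psi^0$ and $\Psi^1$.

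Let φ equal 0 on $(-\infty,1/2]$, equal 1 on $[1,\infty)$, and be linear in between. Define

$$\Phi_i=\Psi_i^0+\Psi_i^1+\gamma\frac{\omega_{i,1}}{\mu_1}+\gamma\Big(1-\frac{\omega_{i,k}}{\mu_k}\Big)\varphi(s_k).$$

These payoffs are $O(\ell)$. By Lemma 8 and (10), the first two terms have gain at least $\gamma(s_1-s_k)$, up to a negligible error. The third has gain $\gamma(1-s_1)$.

The fourth term has average current payoff $\gamma(1-s_k)\varphi(s_k)$. A deviation changes $\varphi(s_k)$ by at most $4/(n\mu_k)$, and $\mathbb E_p(1-\alpha_k/\mu_k)=0$. So its expected deviation payoff has absolute value at most $8\gamma/(n\mu_k^2)=8\gamma/\ell$. Adding up,

$$\Gamma\ge\gamma(1-s_k)(1-\varphi(s_k))-\gamma/16.$$

This gives both bounds.

The first two terms are 0-chains by the symmetry observation, and the third is one trivially. If the level-$k$ bits of all players but at most one are fair coins, Hoeffding's inequality gives

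$$\Pr(s_k>1/2)\le e^{-\Omega(\ell)}.\tag{11}$$

So the fourth term has negligible average in the definition of a chain. ∎

### 3.4 Proof of Theorem 2

We may use fewer than $N$ players, by adding players who receive zero and affect nobody.

**Concatenating blocks.** Take two teams of $n$ players. Let $P=\lfloor n/\ell\rfloor$ and $d=Pk$. Divide the levels into $P$ consecutive blocks of length $k$, each with the means of Lemma 9. Then $|\mu|^2\le2$.

Block $j$ belongs to team $j\bmod2$. Call it *complete* if its statistic $s_k$, computed from that team's bits, exceeds $1/2$. Regard index 0 as complete. Call block $j$ *active* if $j-1$ is the largest complete index of the same parity as $j-1$.

Each team has at most one active block, and that block is determined by the other team's bits. A team receives the payoffs of Lemma 9 in its active block, and zero if it has none. The total gain is thus half the sum of the gains of the active blocks.

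*Gain.* We always have $\Gamma\ge-\gamma/16$. Suppose block $P$ is incomplete, and let $j<P$ be the largest complete index. Then block $j+1$ is active and incomplete, so $\Gamma\ge3\gamma/16$. By (11), averaging over level $d$ gives at least $\gamma/8$.

*Chain property.* Fix a player, and average over the others' bits above level $t$. Let block $j$ contain level $t+1$. By (11), declaring all of the other team's blocks of index at least $j$ incomplete changes this average negligibly.

After that change, activity for our player's team depends only on the other team's bits in blocks before $j$, and none of our team's blocks after $j$ is active. Blocks before $j$ involve only levels at most $t$. Block $j$ is covered by Lemma 9. So the game is an η-chain for a negligible η.

**Parameters.** Let $C_1\ge1$ be an absolute constant such that the payoffs are bounded by $C_1\ell$. Put

$$N'=\min\{N,(128C_1\ell\varepsilon)^{-2}\}.$$

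Suppose first that $N'\ge10\ell$. Choose

$$n=\lfloor N'/2\rfloor,\qquad k=\big\lfloor(128C_1\ell\varepsilon\sqrt n)^{-2/3}\big\rfloor\ge1.$$

Then $\gamma\ge64C_1\ell\varepsilon$ and $d\le\varepsilon^{-2}$. After dividing the payoffs by $C_1\ell$, Lemma 7 applies with $g=8\varepsilon$, since $g/(64d)\ge\varepsilon^3/8>\varepsilon^4$. For $m\ge\varepsilon^{-C}$ it gives

$$\mathsf Q\ge Pk=\Omega\big((N'/\varepsilon)^{2/3}\ell^{-5/3}\big)=\Omega\big(\min\{(N/\varepsilon)^{2/3}\ell^{-5/3},\ \varepsilon^{-2}\ell^{-3}\}\big).$$

**Few players.** If $N'<10\ell$, then $N<10\ell$ for small ε. Use two players and $d=k=\lfloor(48\ell\varepsilon)^{-2/3}\rfloor$ levels, with $\mu_l=k^{-1/2}$ and $\kappa=k^{-3/2}$. Define

$$\Phi_i=(M_0+M_1)(\omega_i,\omega_{3-i})+\frac\kappa\ell\,\frac{\omega_{i,1}}{\mu_1}.$$

By the symmetry observation this is a 0-chain, and its payoffs are bounded by 3. By antisymmetry and (10), its gain is $(\kappa/\ell)(1-s_k)$ up to a negligible error. Averaging over level $k$ gives $\kappa/\ell\ge48\varepsilon$, up to the same error.

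Divide the payoffs by 3 and apply Lemma 7 with $g=8\varepsilon$. This yields

$$\mathsf Q=\Omega\big((\ell\varepsilon)^{-2/3}\big)=\Omega\big((N/\varepsilon)^{2/3}\ell^{-4/3}\big).$$

Both cases give the stated bound. ∎
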